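\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\del{\partial}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\LL{\mathbb L}
\def\cH{\mathcal H}\def\cE{\mathcal E}\def\cV{\mathcal V}\def\cP{\mathcal P}\def\cS{\mathcal S}
\def\Top{\mathrm{Top}}\def\Diff{\mathrm{Diff}}\def\CAT{\mathrm{CAT}}\def\wt{\widetilde}
\DeclareMathOperator{\HE}{HE}\DeclareMathOperator{\hAut}{hAut}
\DeclareMathOperator{\ks}{ks}\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Wh}{Wh}\DeclareMathOperator{\Sq}{Sq}

\begin{document}
\title[$h$-cobordisms with nontrivial fundamental group]{$h$-cobordisms between $4$-manifolds with boundary and nontrivial fundamental group}
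\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify topological $h$-cobordisms rel.\ boundary between compact oriented $4$-manifolds whose fundamental group satisfies the Farrell--Jones conjecture and has cohomological dimension at most four. This extends Goh's theorem for simply-connected manifolds, and the bound on the dimension is sharp. We obtain the smooth classification too, completely when the universal cover is not spin and up to the action of a finite group when it is. For arbitrary fundamental groups, we measure the failure of the classification by the $L$-theory assembly map. We apply these results to pseudoisotopies.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{Goh}, Goh classified the $h$-cobordisms between simply-connected $4$-manifolds with boundary by a Poincar\'e variation and a spin invariant. The closed case is due to Kreck \cite{Kreck} and Lawson \cite{Lawson}. For closed manifolds with fundamental group of odd order, Hambleton--Kreck \cite{HK} computed the group of $h$-cobordisms up to extension. For closed manifolds there are also results on pseudoisotopy, by Stong--Wang \cite{SW} for the group $\Z$ and by Krannich--Kupers \cite{KK} for free groups. Here we allow any boundary and a large class of infinite groups, and several of our results hold for all groups.

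We first fix some terms; details are in Section \ref{invts}. Let $M_0,M_1$ be $4$-manifolds, let $\pi=\pi_1(M_1)$, and let $h\colon\del M_0\to\del M_1$ be an orientation preserving identification of their possibly empty boundaries. Write $\cH^{\CAT}(M_0,M_1,h)$ for the set of $s$-cobordisms rel.\ $h$, up to $\CAT$-isomorphism rel.\ boundary. Write $\HE(M_0,M_1,h)$ for the set of orientation preserving simple homotopy equivalences extending $h$, up to homotopy rel.\ boundary. An $s$-cobordism $W$ induces an element $\varphi_W$ of $\HE(M_0,M_1,h)$. If its ends are smooth, it also has a Kirby--Siebenmann invariant $\ks(W)\in H_1(\pi;\Z/2)$.

Each $y\in\pi_2(M_1)$ with $w_2(y)=0$ determines a Novikov pinch map $n_y\colon M_1\to M_1$. Let $\cE(M_0,M_1,h)$ be the quotient of $\HE(M_0,M_1,h)$ by composition with these maps.

Call $\pi$ a \emph{Farrell--Jones group} if it satisfies the Farrell--Jones conjectures in $K$- and $L$-theory. Examples include hyperbolic groups, CAT(0) groups, solvable groups and $3$-manifold groups; see \cite{Luck}. If such a group is torsion-free then $\Wh(\pi)=0$, so all $h$-cobordisms are $s$-cobordisms and all homotopy equivalences are simple.

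\begin{thm}\label{main}
Suppose that $\pi$ is a Farrell--Jones group with $\cd\pi\le4$, and that $\ks(M_0)=\ks(M_1)$.
\begin{enumerate}
\item The map $\varphi\colon\cH^{\Top}(M_0,M_1,h)\to\HE(M_0,M_1,h)$ is injective.
\item The induced map $\cH^{\Top}(M_0,M_1,h)\to\cE(M_0,M_1,h)$ is surjective. If $\wt M_1$ is spin, it is bijective. Otherwise each fiber is a torsor over $H_1(\pi;\Z/2)$.
\item Let $M_0,M_1,h$ be smooth. If $\wt M_1$ is not spin, then $\cH^{\Diff}(M_0,M_1,h)\to\cE(M_0,M_1,h)$ is bijective. If $\wt M_1$ is spin, then $\cH^{\Diff}\to\cH^{\Top}$ has image $\ks^{-1}(0)$, and its nonempty fibers are the orbits of an action of $H_2(\pi;\Z/2)$.
\end{enumerate}
\end{thm}

The condition $\ks(M_0)=\ks(M_1)$ is necessary for an $h$-cobordism to exist. Part (1) holds even for $\cd\pi\le5$. Both bounds are sharp: (2) fails for $\Z^5$ and (1) fails for $\Z^6$ (Proposition \ref{sharp}).

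Next we express the classification in Goh's invariants, taken over $\Lambda=\Z\pi$. Consider the following condition on a $4$-manifold $M$:
\begin{equation}\tag{$*$}
\del M\neq\emptyset\quad\text{and}\quad H_1(M,\del M;\Lambda)\text{ is projective.}
\end{equation}
Call a self-map of $M$ \emph{untwisted} if it has a lift to $\wt M$ that is the identity over $\del M$. Suppose that $\del M\ne\emptyset$ and either $\pi=1$, or $\del M$ is connected and $\pi_1(\del M)\to\pi$ is onto. Then $(*)$ holds, and every self-map fixing $\del M$ is untwisted. This covers all $4$-dimensional $2$-handlebodies.

An untwisted equivalence $f$ has a variation $\Delta_f$ in the group $\cV(M)$ of $\Lambda$-linear Poincar\'e variations. If $\wt M$ is spin, it also has a spin invariant $\Theta(f)\in H^1(M,\del M;\Z/2)$.

\begin{thm}\label{explicit}
In the setting of Theorem \ref{main}, suppose that $M_0$ satisfies $(*)$. Fix a homotopy equivalence $F\colon M_1\to M_0$ extending $h^{-1}$. Let $\cH_F^{\CAT}\subset\cH^{\CAT}(M_0,M_1,h)$ consist of those $W$ for which $f=F\circ\varphi_W$ is untwisted.
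\begin{enumerate}
\item If $\wt M_0$ is not spin, then $W\mapsto(\ks(W),\Delta_f)$ is a bijection
\[\cH_F^{\Top}\to H_1(\pi;\Z/2)\times\cV(M_0).\]
If $M_0,M_1,h$ are smooth, then $W\mapsto\Delta_f$ is a bijection $\cH_F^{\Diff}\to\cV(M_0)$.
\item If $\wt M_0$ is spin, then $W\mapsto(\Theta(f),\Delta_f)$ is a bijection
\[\cH_F^{\Top}\to H^1(M_0,\del M_0;\Z/2)\times\cV(M_0).\]
\end{enumerate}
When $M_0=M_1$ and $h,F$ are identity maps, these are group isomorphisms.
\end{thm}

For $\pi=1$, Theorem \ref{main}(3) gives $\cH^{\Diff}=\cH^{\Top}$, and Theorem \ref{explicit} becomes \cite[Theorem 1.1]{Goh} for nonempty boundary.

Both theorems come from a result about arbitrary groups. Let $\cS_n(B\pi)$ be Ranicki's structure group, which measures the failure of the connective $L$-theory assembly map to be an isomorphism.

\begin{thm}\label{all}
Let $\pi$ be arbitrary.
\begin{enumerate}
\item There is a map $\bar s\colon\cE(M_0,M_1,h)\to\cS_5(B\pi)$ such that a class $e$ is induced by a topological $s$-cobordism if and only if $\bar s(e)=0$ and $\ks(M_0)=\ks(M_1)$.
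\item The fibers of $\cH^{\Top}\to\HE$ have at most $|\cS_6(B\pi)|$ elements. If $\wt M_1$ is spin, so do the fibers of $\cH^{\Top}\to\cE$. Otherwise the latter have at most $|\cS_6(B\pi)|\cdot|H_1(\pi;\Z/2)|$ elements.
\item If $M_0,M_1,h$ are smooth and $\wt M_1$ is not spin, then $\cH^{\Diff}\to\cH^{\Top}$ is injective, and the two sets have the same image in $\cE$.
\end{enumerate}
\end{thm}

In particular, homeomorphic closed oriented smooth $4$-manifolds with nonspin universal covers are smoothly $s$-cobordant, whatever their fundamental group.

\begin{rmk}
Two things are not determined here. The first is the exact size of the fibers in Theorem \ref{all}(2) when $\cS_6(B\pi)\ne0$. The second is the stabilizer of the $H_2(\pi;\Z/2)$-action when $\wt M_1$ is spin. Proposition \ref{free} shows that this action is free for a large class of manifolds.
\end{rmk}

The main new step is a localization argument. Certain structures on $M\times I$ that surgery theory cannot rule out are shown to be supported in a $5$-dimensional submanifold whose fundamental group is the free product of a surface group and a free group. There, Kreck's modified surgery \cite{SAD} shows that they do not change the manifold.

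Several other ingredients have precedents. The use of pinch maps to realize normal invariants is due to Novikov, Wall, Cochran--Habegger \cite{CH} and Kirby--Taylor \cite{KT}. Poincar\'e variations are due to Saeki \cite{Saeki}, and the spin invariant to Orson--Powell \cite{OP}. Our realization of variations uses the lifting method of Hambleton--Kreck and Baues--Bleile \cite{BB}. It overlaps with the work of Conway--Kasprowski \cite{CK} on extending maps of a $\pi_1$-surjective boundary to equivalences. For mapping cylinders, $\ks(W)$ is the Casson--Sullivan invariant, which was realized in other settings in \cite{SW,Galvin}. The $H_2$-action is the one underlying \cite{OPR}.

\subsection*{Organization}
Section \ref{invts} defines the invariants and computes $\cE$ under $(*)$. Section \ref{surgery} collects the surgery theory. Existence and uniqueness are treated in Sections \ref{existence} and \ref{uniqueness}. The theorems and their sharpness are proved in Section \ref{proof}, and Section \ref{pseudo} applies them to pseudoisotopies.

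\subsection*{Conventions}
Manifolds are compact, connected and oriented, except for the auxiliary submanifolds and bordisms in the proofs. Homotopies are rel.\ boundary. For a $4$-manifold $M$ we put $A=\pi_2(M)$, write $w\colon A\to\Z/2$ for the restriction of $w_2$, and put $A_0=\ker w$. Thus $\wt M$ is spin exactly when $w=0$. Coinvariants of a module $L$ are written $L_\pi$. The complement $M^\circ$ of a point in the interior of $M$ is smoothable \cite[\S8.2]{FQ}, and we make general position arguments there.

\section{Invariants of $h$-cobordisms rel.\ boundary}\label{invts}
\subsection{$h$-cobordisms}
We use the definitions of \cite[\S2.1]{Goh}, which do not need simple connectivity. Stacking satisfies $\varphi_{W'*W}=\varphi_{W'}\circ\varphi_W$. If $W$ is an $s$-cobordism, then $W\times I$ is a $6$-dimensional $s$-cobordism from $M_0\times I$ to the union of $W$ with its reflection. By the $s$-cobordism theorem, stacking therefore defines a groupoid. We write $\cH^{\CAT}(M)$ and $\hAut(M)$ for the groups $\cH^{\CAT}(M,M,\id)$ and $\HE(M,M,\id)$.

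If the ends of $W$ are smooth, then $\ks(W)\in H^4(W,\del W;\Z/2)\cong H_1(\pi;\Z/2)$ is the relative Kirby--Siebenmann class. If they are topological with nonempty boundary and $\ks(M_0)=\ks(M_1)$, their stable tangent bundles have lifts to $BO$ that agree under $h$. We fix such lifts, the same at both ends when $M_0=M_1$ and $h=\id$, and define $\ks(W)$ relative to them. This invariant is additive under stacking.

\subsection{Pinch maps}
Let $\alpha\in\pi_4(M)$ have trivial Hurewicz image in $H_4(\wt M)$. Then
\[n_\alpha\colon M\to M\vee S^4\xrightarrow{\id\vee\alpha}M\]
is a simple homotopy equivalence. It differs from the identity by the class of $\alpha$ in $H^4(M,\del M;\pi_4M)=\pi_4(M)_\pi$. Naturality of difference classes gives $n_\alpha n_\beta\simeq n_{\alpha+\beta}$, and $f n_\alpha\simeq n_{f_*\alpha}f$ for an orientation preserving equivalence $f$.

Let $\eta$ denote the Hopf map and its suspensions, and write $n_y=n_{y\eta^2}$ for $y\in A$. Let $\Pi\subset\pi_4(M)$ be the subgroup of classes that factor through a wedge of $2$-spheres.

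\begin{lemma}\label{pinch}
\begin{enumerate}
\item If $x\in A$, $\beta\in\pi_3(M)$ and $\alpha=[x,\beta]+w(x)\beta\eta$, then $n_\alpha\simeq\id$.
\item The rule $y\mapsto n_y$ is a homomorphism $(A_0/2A)_\pi\to\hAut(M)$. Its image $\cP$ is normal and contains $n_\alpha$ for all $\alpha\in\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Embed $x$ in $M^\circ\times(0,1)$ with normal disc bundle $\nu$. After a homotopy, the projection $M\times I\to M$ factors on $\nu$ through the zero section. Collapsing the boundary of each fiber of $\nu$ gives an $S^3$-bundle over $S^2$ with a section. This is $(S^2\vee S^3)\cup e^5$, with attaching map $\pm[\iota_2,\iota_3]+w(x)\iota_3\eta$ \cite{JW}. Redefine the projection on $\nu$, outside an open ball, using $x\vee\beta$. Joining the ball to $M\times\{1\}$ gives a homotopy from $\id$ to $n_\alpha$, after changing the sign of $x$ if necessary.

(2) Write $\alpha\sim\alpha'$ if $n_\alpha\simeq n_{\alpha'}$. By Hilton's theorem, $\Pi$ is generated by the classes $y\eta^2$, $[x,y]\eta$ and $[[x,y],z]$. By (1), $[[x,y],z]\sim w(z)[x,y]\eta$. We also have
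\[(x+y)\eta^2=x\eta^2+y\eta^2+[x,y]\eta,\qquad [x,y\eta]=[x,y]\eta\pm[[x,y],y],\]
the second being the Barcus--Barratt formula \cite{BaBa}. So $\Pi/{\sim}$ is generated by the $y\eta^2$, and (1) gives
\[w(x)\,y\eta^2\sim(1+w(y))[x,y]\eta .\]
Taking $x=y\notin A_0$ shows $y\eta^2\sim0$. Taking $x,y\in A_0$ shows that $y\mapsto n_y$ is additive on $A_0$. Finally $(2x)\eta^2=4(x\eta^2)=0$, and normality follows from $fn_y\simeq n_{f_*y}f$.
\end{proof}

Put $K(M)=\{W\in\cH^{\Top}(M)\mid\varphi_W\in\cP\}$. The nonempty fibers of $\cH^{\Top}(M_0,M_1,h)\to\cE(M_0,M_1,h)$ are torsors over $K(M_1)$.

\subsection{Variations}
For the rest of this section, assume $(*)$, $\cd\pi\le4$ and $\Wh(\pi)=0$. Put $A'=H_2(M,\del M;\Lambda)$. Let $j\colon A\to A'$ be the natural map and $\lambda\colon A'\times A\to\Lambda$ the intersection pairing.

By $(*)$, the first homology splits off $C_*(M,\del M;\Lambda)$ up to chain equivalence. Hence $H^2(M,\del M;L)=\Hom_\Lambda(A',L)$ for every module $L$, and $\lambda$ identifies $A$ with the dual of $A'$. For $\Delta\in\Hom_\Lambda(A',A)$, define $\Delta^!$ by $\lambda(a,\Delta^!b)=\overline{\lambda(b,\Delta a)}$. Following \cite{Saeki}, set
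\[\cV(M)=\{\Delta\mid\Delta+\Delta^!=\Delta j\Delta^!\},\qquad\Delta_1*\Delta_2=\Delta_1+(\id-\Delta_1j)\Delta_2.\]
If $f$ is untwisted with lift $\tilde f$, put $\Delta_f[z]=[z-\tilde fz]$. Then $\Delta_{fg}=\Delta_f*\Delta_g$, and $\Delta_{n_\alpha}=0$.

Dually, $C_*(M;\Lambda)$ is equivalent to the sum of a projective complex in degrees $\le2$ and the projective module $H_3(\wt M)$ in degree $3$. So $\wt M$ is homotopy equivalent to a wedge of $2$- and $3$-spheres. Moreover $\pi_3(M)\cong\Gamma(A)\oplus H_3(\wt M)$, where $\Gamma$ is Whitehead's quadratic functor with universal map $\gamma$.

\begin{lemma}\label{gamma}
We have $H_1(\pi;\Gamma(A))=0$. The map sending $\gamma(x)\in\Gamma(A)_\pi$ to the form $(a,b)\mapsto a(x)\overline{b(x)}$ on $H^2(M;\Lambda)$ is injective.
\end{lemma}
\begin{proof}
A cellular chain complex with one vertex gives exact sequences
\[0\to A\to C\to J\to0,\qquad0\to J\to C_1\to I_\pi\to0.\]
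Here $C=\operatorname{coker}\del_3$ and $C_1$ are finitely generated projective, and $I_\pi$ is the augmentation ideal. As $\pi$ is torsion-free, $\Gamma$ preserves projectivity. Viewing $\Gamma$ as symmetric tensors, $\Gamma(I_\pi)$ is the kernel of the surjection $1\otimes\varepsilon\colon\Gamma(\Lambda)\to\Lambda$, so it too is projective. There are exact sequences
\begin{gather*}
0\to J\otimes I_\pi\to\Gamma(C_1)/\Gamma(J)\to\Gamma(I_\pi)\to0,\\
0\to A\otimes J\to\Gamma(C)/\Gamma(A)\to\Gamma(J)\to0.
\end{gather*}
For $i\ge1$, dimension shifting gives
\[H_i(\pi;\Gamma(J))\cong H_{i+1}(\pi;J\otimes I_\pi)\cong H_{i+4}(\pi)=0,\qquad H_i(\pi;A\otimes J)\cong H_{i+5}(\pi)=0.\]
Thus $\Gamma(C)/\Gamma(A)$ has no homology in positive degrees. So $H_1(\pi;\Gamma(A))=0$, and $\Gamma(A)_\pi$ injects into $\Gamma(C)_\pi$.

The group $\Gamma(C)_\pi$ injects into the hermitian forms on $C^*$. It suffices to check this for $C=\Lambda$, where a basis of $\Gamma(\Lambda)_\pi$ maps to the independent elements $1$ and $g+g^{-1}$. Since $C^*$ surjects onto $H^2(M;\Lambda)$, the lemma follows.
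\end{proof}

Let $c\colon M\to P$ be the Postnikov $2$-type.

\begin{prop}\label{variations}
The variations of untwisted elements of $\hAut(M)$ are exactly the elements of $\cV(M)$.
\end{prop}
\begin{proof}
Equivariant maps $\wt M\to\wt P=K(A,2)$ that agree with $\tilde c$ over $\del M$ are classified by their difference from $\tilde c$. This is an element $\Delta$ of $H^2(M,\del M;A)=\Hom_\Lambda(A',A)$. Write $c_\Delta\colon M\to P$ for the corresponding map, so that $cf\simeq c_{\Delta_f}$.

The only obstruction to compressing $c_\Delta$ into $M$ is the image of $[M]$ in $H^4(M,\del M;\pi_4(P,M))=H_4(P,M)=\pi_3(M)_\pi$. The sequence of the pair identifies $H_4(P)$ with the subgroup $\Gamma(A)_\pi$. So the obstruction is $t=d_*[DM]\in H_4(P)$, where $d=c_\Delta\cup c$ is defined on the double of $M$.

By Lemma \ref{gamma}, $t=0$ if and only if the form given by evaluating cup products on $t$ vanishes on $H^2(P;\Lambda)\cong A'$. For $a\in A'$, the class $d^*a$ is the pullback of $a$ under the folding map, minus the class dual to $\Delta^!a$ in the first copy of $M$. The form is therefore
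\[-\lambda(a,\Delta^!b)-\overline{\lambda(b,\Delta^!a)}+\lambda(j\Delta^!a,\Delta^!b)=-\lambda\big(a,(\Delta+\Delta^!-\Delta j\Delta^!)b\big).\]
Hence $\Delta$ is the variation of an untwisted map $f$ exactly when $\Delta\in\cV(M)$.

Such an $f$ has degree one and is an isomorphism on $\pi_1$. Its only possible surgery kernel is a projective module $K_2$, and $C_*(M;\Lambda)\simeq C_*(M;\Lambda)\oplus K_2[2]$ \cite[Chapter 2]{Wall}. Thus $\Lambda^n\oplus K_2\cong\Lambda^n$ for some $n$. Kaplansky's theorem \cite{Kap} gives $K_2=0$, so $f$ is a homotopy equivalence.
\end{proof}

\subsection{The spin invariant}
Write $w_2(M)=w\circ c$ with $w\colon P\to K(\Z/2,2)$. An equivalence $f$ is covered by a canonical automorphism of the Spivak fibration, which gives a homotopy $wcf\simeq wc$. A homotopy $H\colon cf\simeq c$ gives a second one. Let $\Theta(f,H)\in H^1(M,\del M;\Z/2)$ be their difference.

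If $\wt M$ is spin, we take $w$ to factor through $B\pi$. For untwisted $f$, the unique homotopy over $B\pi$ can then replace $H$, and we obtain an invariant $\Theta(f)$. It is additive, since untwisted maps act trivially on $H^1(M,\del M;\Z/2)$. For $\pi=1$ it is the invariant of \cite{OP,Goh}.

\begin{prop}\label{computeE}
Let $\cE_0$ be the group of untwisted elements of $\hAut(M)$, modulo $\cP$. If $\wt M$ is not spin, then $\Delta\colon\cE_0\to\cV(M)$ is an isomorphism. If $\wt M$ is spin, then $(\Theta,\Delta)\colon\cE_0\to H^1(M,\del M;\Z/2)\times\cV(M)$ is an isomorphism.
\end{prop}
\begin{proof}
By Proposition \ref{variations}, it remains to study those $f$ with $\Delta_f=0$, that is, with a homotopy $H\colon cf\simeq c$. Lemma \ref{gamma} gives $H^3(M,\del M;\pi_3M)=H_1(\pi;\pi_3M)=0$. By obstruction theory, $(f,H)$ can therefore be deformed to a pair $(n_\alpha,H_\alpha)$, where $H_\alpha$ is supported in the pinching ball. Put $\Theta(\alpha)=\Theta(n_\alpha,H_\alpha)$.

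Glue two copies of $M\times I$ along their boundaries, using $n_\alpha$ on one end and the identity elsewhere. This gives a Poincar\'e complex $X$ with a folding map to $M\cup_\alpha e^5$. The two homotopies defining $\Theta(\alpha)$ glue the copies of $w_2(M)$ to $w_2(X)$ and to the pullback of $w$, respectively. The Wu formula gives
\[\langle\Theta(\alpha)\cup z,[M]\rangle=\langle\Sq^2z+w\cup z,e^5\rangle\qquad\text{for }z\in H^3(M;\Z/2).\]
Identify $H^1(M,\del M;\Z/2)$ with $H_3(M;\Z/2)=(H_3(\wt M)/2)_\pi$. Then $\Theta$ vanishes on $\Pi$, sends $\beta\eta$ to $\beta$, and sends $[x,\beta]$ to $w(x)\beta$. These classes generate $\pi_4(M)$, by Hilton's theorem. So $\Theta$ is onto, and its kernel in $\pi_4(M)_\pi$ is generated by $\Pi$ and the classes of Lemma \ref{pinch}(1). Thus $\Theta(\alpha)=0$ implies $n_\alpha\in\cP$. This proves the spin case.

Suppose $w\ne0$. A self-homotopy of $c$ is a class $v\in H^1(M,\del M;A)$, and $\Theta(\id,v)=w_*v$. The map $w_*$ is onto, because $H_1(M,\del M;\Lambda)$ is projective. Hence every value of $\Theta$ is taken by some $\alpha'$ with $n_{\alpha'}\simeq\id$. Subtracting such an $\alpha'$ from $\alpha$ shows that $n_\alpha\in\cP$ for all $\alpha$.
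\end{proof}

\section{Surgery theory}\label{surgery}
\subsection{Classical surgery}
Let $\LL$ be the $1$-connective quadratic $L$-spectrum of $\Z$, so that $\pi_i\LL=0,\Z/2,0,\Z$ for $i=1,2,3,4$. The structure groups of \cite{Ran} are functors of a space $X$, and fit into exact sequences
\[H_n(X;\LL)\to L_n^s(\Z\pi_1X)\to\cS_n(X)\to H_{n-1}(X;\LL)\to L^s_{n-1}(\Z\pi_1X).\]
For a $4$- or $5$-manifold $M$, the pair $(B\pi,M)$ is $2$-connected. So $H_6(B\pi,M;\LL)=H_4(B\pi,M;\Z/2)$ and $H_5(B\pi,M;\LL)=(\pi_2M/2)_\pi$. We obtain a natural exact sequence
\begin{multline}\label{les}
H_4(B\pi,M;\Z/2)\to\cS_6(M)\to\cS_6(B\pi)\\
\to(\pi_2M/2)_\pi\xrightarrow{\ \iota\ }\cS_5(M)\to\cS_5(B\pi).
\end{multline}

If $\pi$ is a torsion-free Farrell--Jones group, then the nonconnective assembly map is an isomorphism. The cofiber of $\LL$ in the nonconnective spectrum has no homotopy in positive degrees. Therefore
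\begin{equation}\label{FJ}
\cS_n(B\pi)=0\quad\text{for }n>\cd\pi .
\end{equation}

We use the following standard facts.

\smallskip
\noindent\textbf{(S1)} \cite{Wall,Ran,Ran2}. Let $f\colon N'\to N$ be a simple homotopy equivalence of $n$-manifolds, $n\ge4$, which is a homeomorphism on the boundary. The total surgery obstruction of its mapping cylinder, rel.\ boundary, is an element $s(f)\in\cS_{n+1}(N)$ lifting the normal invariant. It vanishes if and only if $f$ is induced by a topological $s$-cobordism. (For $n=4$ this is $5$-dimensional surgery, so it needs no hypothesis on the group.) It is natural under extension by the identity along codimension zero inclusions, and $s(gf)=s(g)+g_*s(f)$. For $n\ge5$, it identifies the topological structure set of $N$ rel.\ boundary with $\cS_{n+1}(N)$.

Taking the domain of a structure on $M\times I$ therefore gives an exact sequence of groups
\begin{equation}\label{kerphi}
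\cS_6(M)\to\cH^{\Top}(M)\xrightarrow{\ \varphi\ }\hAut(M).
\end{equation}

\noindent\textbf{(S2)} \cite[Annex C]{KS}, \cite{TW}. A normal invariant of $N$ has a Kervaire class $k\in H^2(N,\del N;\Z/2)$ and a class $l\in H^4(N,\del N;\Z)$. It changes $\ks$ by $k^2+l\bmod2$, and changes the Hirzebruch class $L_1$ by $\pm8l$. If $\dim N=5$ and $H_3(\pi_1N;\Z/2)=0$, then its surgery obstruction is, $2$-locally, the image of $l\cap[N]$ under the assembly map $H_1(\pi_1N;\Z)\to L_5^s(\Z\pi_1N)$.

\smallskip
\noindent\textbf{(S3)} \cite[Essays I, IV]{KS}. A smoothing of the boundary of a $5$-manifold $W$ extends to $W$ if and only if $\ks(W)=0$. The extensions, up to isotopy rel.\ boundary, form a torsor over $H^3(W,\del W;\Z/2)\cong H_2(W;\Z/2)$. This action is natural under codimension zero inclusions.

\subsection{Modified surgery}
For $w\colon X\to K(\Z/2,2)$, let $\Omega_n^{\CAT}(X;w)$ be the bordism group of oriented manifolds $N\to X$ equipped with an identification of $w_2(N)$ with the pullback of $w$. It has spectral sequences with $E^2$-terms
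\[H_p(X;\Omega_q^{\CAT\mathrm{Spin}})\qquad\text{and}\qquad H_p(\pi_1X;\Omega_q^{\CAT}(\wt X;w)).\]
We have $\Omega_q^{\Top\mathrm{Spin}}=\Z,\Z/2,\Z/2,0,\Z,0,0$ for $q=0,\dots,6$. A closed topological spin $4$-manifold has $\ks=\sigma/8\bmod2$, and the $E_8$-manifold generates $\Omega_4^{\Top\mathrm{Spin}}$ \cite[\S10.2]{FQ}.

\begin{lemma}\label{bordism}
Let $P$ be a $2$-type with fundamental group $G$ and free abelian $\pi_2$.
\begin{enumerate}
\item If $G$ is free, then $\Omega_5^{\Top}(P;0)$ is torsion-free.
\item If $G=1$, then $\Omega_5^{\Diff}(P;w)=0$.
\item If $BG$ is a $2$-complex and $w$ is nonzero on $\pi_2$, then $\Omega_5^{\Diff}(P;w)\to\Omega_5^{\Top}(P;w)$ is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\wt P$ as a weak product of copies of $\mathbb{CP}^\infty$, with $w$ nonzero on at most one factor. The twisted spin bordism of $\mathbb{CP}^\infty$ is spin$^c$ bordism, and its reduced untwisted spin bordism is spin$^c$ bordism shifted by two. The spin$^c$ bordism groups in degrees $0,\dots,5$ are $\Z,0,\Z,0,\Z^2,0$. Splitting the product stably, we find that $\Omega_q^{\Diff}(\wt P;w)$ is zero for $q=3,5$ and torsion-free for $q=4$. The same holds topologically if $w=0$.

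This proves (2). It also proves (1), since $H_1$ of a free group with torsion-free coefficients is torsion-free.

For (3), we have $\Omega_5^{\Diff}(P;w)=H_1(G;\Omega_4^{\Diff}(\wt P;w))$, and the corresponding topological term also survives to $E^\infty$. It therefore suffices to split the map $\Omega_4^{\Diff}(\wt P;w)\to\Omega_4^{\Top}(\wt P;w)$ equivariantly. This map is a rational isomorphism with image the kernel of $\ks$. Map the Chern manifold $*\mathbb{CP}^2$ and $\mathbb{CP}^2$ to the factor on which $w\neq0$. Their difference is a torsion class with $\ks=1$. So $\Omega_4^{\Diff}$ maps isomorphically to $\Omega_4^{\Top}$ modulo torsion, which gives the splitting.
\end{proof}

The next statement is a form of Kreck's theorem \cite[Theorem B]{SAD}. We include a direct proof.

\begin{prop}\label{cancel}
Let $U,U'$ be $\CAT$ $5$-manifolds with the same nonempty boundary, and let $G=\pi_1(U)$. Suppose that:
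\begin{enumerate}
\item $U\cup-U'$ is nullbordant in $\Omega_5^{\CAT}(P;w)$, where $P$ is a $2$-type and both $U\to P$ and $U'\to P$ are isomorphisms on $\pi_1$ and $\pi_2$;
\item $\Wh(G)=0$, and every element of $L_6(\Z G)$ is the surgery obstruction of a $\CAT$ normal invariant of $U\times I$ rel.\ boundary.
\end{enumerate}
Then $U$ and $U'$ are $\CAT$-isomorphic rel.\ boundary.
\end{prop}
\begin{proof}
View a nullbordism $R$ as a bordism rel.\ boundary from $U$ to $U'$. After surgery below the middle dimension \cite[Proposition 4]{SAD}, both inclusions are isomorphisms on $\pi_1$ and $\pi_2$. By duality, $(R,U)$ has cohomology only in degree three, for all local coefficients.

The only obstruction to a retraction $r\colon R\to U$ is then the boundary map $\pi_3(R,U)\to\pi_2(U)$, which is zero. The only obstruction to identifying the stable normal bundle $\nu_R$ with $r^*\nu_U$, rel.\ $U$, has coefficients in $\pi_3(B\CAT)=0$. The restriction $r|_{U'}$ has degree one and is an isomorphism on $\pi_1$ and $\pi_2$. By duality it is a homotopy equivalence. Thus $r|_{U'}$ is a structure on $U$ normally bordant to the identity. By (2) and the surgery exact sequence, it is the trivial structure.
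\end{proof}

\section{Realizing invariants}\label{existence}
We first work in a $4$-manifold $N\simeq S^2\vee\bigvee S^1$, such as a neighborhood of a generically immersed sphere. Let $\Phi=\pi_1(N)$, a free group. By \eqref{les} and \eqref{FJ},
\begin{equation}\label{plumb}
\cS_6(N)=0,\qquad\iota\colon\Z/2=(\pi_2N/2)_\Phi\xrightarrow{\ \cong\ }\cS_5(N).
\end{equation}

For any $4$-manifold $M$ and any $W\in\cH^{\Top}(M)$, let $X_W$ be the closed manifold $W\cup_\del(M\times I)$. Suppose that $V\in\cH^{\Top}(N)$ has $\varphi_V\simeq n_y$. Then the complement $X^\circ$ of an open ball in $X_V$ maps to $N$, by the projection on $N\times I$ and by $y\eta^2$ on $\del X^\circ=S^4$. Since $H^2(V,\del V;\Z/2)\cong H_3(N;\Z/2)=0$, the class $w_2(X^\circ)$ is the pullback of $w_2(N)$. So $X^\circ$ is a nullbordism of $(S^4,y\eta^2)$ in $\Omega_4^{\Top}(N;w_2)$.

The following refines the normal invariant formula of \cite{CH} and \cite[Theorem 18]{KT}.

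\begin{lemma}\label{spinch}
For every $4$-manifold $M$ and every $y\in A_0$, we have $s(n_y)=\iota(y)$.
\end{lemma}
\begin{proof}
By naturality we may replace $M$ by a neighborhood $N$ of an immersed sphere representing $y$. This $N$ is spin. By \eqref{plumb}, it suffices to show that $s(n_y)\ne0$. Otherwise some $V$ has $\varphi_V\simeq n_y$. Composing $X^\circ\to N$ with the collapse $N\to S^2$ then shows that $\eta^2$ is zero in $\wt\Omega_4^{\Top\mathrm{Spin}}(S^2)=\Z/2$. But $\eta^2$ is the generator.
\end{proof}

\begin{prop}\label{exist}
Let $\bar s(f)$ be the image of $s(f)$ in $\cS_5(B\pi)$. Then $\bar s$ is well defined on $\cE(M_0,M_1,h)$. The class of $f$ is induced by a topological $s$-cobordism if and only if $\bar s(f)=0$ and $\ks(M_0)=\ks(M_1)$.
\end{prop}
\begin{proof}
We have $s(n_yf)=\iota(y)+(n_y)_*s(f)$, and $n_y$ is the identity on $\pi_1$ and $\pi_2$. So $\bar s$ is well defined. The two conditions are clearly necessary.

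If $\bar s(f)=0$, then $s(f)=\iota(y)$ for some $y\in\pi_2(M_1)$, by \eqref{les}. The Kervaire class of $f$ is then dual to $y$. The signatures of $M_0$ and $M_1$ agree, so (S2) gives $\ks(M_0)-\ks(M_1)=y\cdot y=w(y)$ modulo two. If this vanishes, then $y\in A_0$ and $s(n_yf)=2\iota(y)=0$. Now apply (S1).
\end{proof}

\begin{prop}\label{kappa}
If $\wt M$ is not spin, there is a surjective homomorphism $\kappa\colon K(M)\to H_1(\pi;\Z/2)$. It agrees with $\ks$ whenever the latter is defined.
\end{prop}
\begin{proof}
For $W\in K(M)$, a homotopy from $\varphi_W$ to a pinch map extends the map $M\times I\to B\pi$ over $X_W$. Let $\kappa(W)$ be the image of $\ks(X_W)\cap[X_W]$ in $H_1(\pi;\Z/2)$.

If $\del M\neq\emptyset$, the extension is unique up to homotopy. If $M$ is closed, another choice changes $\kappa(W)$ by a multiple of an element $z\in\pi$ that acts trivially on $A$. Choose $a\in A$ with $w(a)=1$. The intersection numbers $a\cdot z^ia=a\cdot a$ in $\wt M$ are all odd. So $z$ has finite order, as $\pi$ acts properly. No power of $z$ has order two, since such an element $\tau$ pairs off the intersection points of $a$ and $\tau a$. Thus $z$ has odd order, and $\kappa$ is well defined. It is a homomorphism because $X_{W'*W}$ is bordant over $B\pi$ to $X_{W'}\sqcup X_W$. It agrees with $\ks$ by naturality of the Kirby--Siebenmann class.

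Given $g\in\pi$, let $N\simeq S^2\vee\bigvee S^1$ be a neighborhood of an immersed sphere representing $a$, together with a $1$-handle representing $g$. Put $y=ga-a\in\pi_2(N)$. Then $w(y)=0$ and $\iota(y)=0$, so Lemma \ref{spinch} gives $V\in K(N)$ with $\varphi_V\simeq n_y$. We claim that $\kappa(V)=g$ in $H_1(\Phi;\Z/2)$. Extending $V$ by a product over the rest of $M$ will then prove surjectivity.

Let $u\in H^1(\Phi;\Z)$ be dual to one of the circles. Let $Q\subset X^\circ$ be the transverse preimage of a point on that circle. It is spin, since its map to $N$ is constant. If the circle is not $g$, then $Q$ is closed, and we put $\hat Q=Q$. If it is $g$, the preimage of the point under $y\colon S^2\to N$ bounds a disc $D$ that is mapped over the sphere $a$. We may arrange that the preimage of $D$ under $\eta^2$ is $T^2\times D$, where $T^2$ has the Lie framing. Then $\del Q=T^2\times\del D$, and we put $\hat Q=Q\cup(T^2\times D)$.

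In both cases $\hat Q$ is dual to $u$ in $X_V$. Its signature $\langle L_1(X_V)\cup u,[X_V]\rangle$ is additive in $V\in K(N)$. By \eqref{kerphi} and \eqref{plumb}, $K(N)$ embeds in the $2$-torsion group $\cP$. Hence $\sigma(Q)=\sigma(\hat Q)=0$.

In the first case, it follows that $\ks(\hat Q)=0$. In the second case, $w(a)=1$ makes the spin structure on $\del Q$ nonbounding in the $\del D$ direction, so $\del Q$ is $T^3$ with the Lie spin structure. This bounds a smooth spin manifold of signature $\pm8$, the exterior of a fiber in the rational elliptic surface. Gluing it to $Q$ gives $\ks(\hat Q)=\ks(Q)=1$. Thus $\langle\ks(X_V)\cup u,[X_V]\rangle=u(g)\bmod 2$ for all $u$, as claimed.
\end{proof}

\section{Uniqueness of $h$-cobordisms}\label{uniqueness}
The main result of this section holds for every group $\pi$.

\begin{thm}\label{local}
The composite $H_4(B\pi,M;\Z/2)\to\cS_6(M)\to\cH^{\Top}(M)$ is trivial.
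\end{thm}

We begin by localizing a class to a submanifold with a small fundamental group.

\begin{lemma}\label{embed}
Every $\zeta\in H_4(B\pi,M;\Z/2)$ is in the image of $H_4(BG,U;\Z/2)$, where $U\subset M^\circ\times(0,1)$ is a smooth codimension zero submanifold, $G=\pi_1(U)$, and the following hold.
\begin{enumerate}
\item $G$ is the free product of a free group and the group of a closed aspherical surface.
\item $U$ is homotopy equivalent to a $3$-complex, and $H_3(U;\Z/2)\cong\Z/2$ is generated by an embedded closed $3$-manifold $Y$ with a nowhere zero normal field.
\item The generator is also represented by a map $Y'\to U$, where $Y'$ is a closed $3$-manifold with free fundamental group on which $w_2(U)$ vanishes.
\end{enumerate}
\end{lemma}
\begin{proof}
The auxiliary manifolds in this proof are unoriented.

\emph{Step 1: representing $\zeta$.} The class $\del\zeta\in H_3(M;\Z/2)$ is dual to some $x\in H^1(M,\del M;\Z/2)$. So it is represented by a closed hypersurface $Y_0\subset M^\circ$, with $w_1(Y_0)=x|_{Y_0}$. By Thom's theorem, $\zeta$ is represented by a map $(Z_1,Y_1)\to(B\pi,M)$ from a $4$-manifold with boundary.

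The $3$-manifolds $Y_0$ and $Y_1$ have the same fundamental class in $M$. Their only other independent Stiefel--Whitney numbers over $M$ are $\langle w_1^2u,[Y_i]\rangle$, for $u\in H^1(M;\Z/2)=H^1(\pi;\Z/2)$. These vanish for $Y_1$, which bounds over $B\pi$. They vanish for $Y_0$ because $x^2u$ comes from $B\pi$, where $[Y_0]$ is zero. So $Y_0$ and $Y_1$ are bordant over $M$ \cite{CF}. We may therefore represent $\zeta$ by $b\colon(Z_0,Y_0)\to(B\pi,M)$, with $Z_0$ connected and $b|_{Y_0}$ the embedding.

\emph{Step 2: embedding most of $Z_0$.} Let $\tau=TZ_0\oplus\det TZ_0$. Over $Y_0$, this oriented bundle is identified with $T(M\times I)$. Choose a closed connected aspherical surface $\Sigma$ in the interior of $Z_0$ as follows. If $\wt M$ is not spin, take any such surface. If $\wt M$ is spin, extend $w_2(M)$ to $w\colon B\pi\to K(\Z/2,2)$, and take $\Sigma$ dual to the difference $w_2(\tau)-b^*w\in H^2(Z_0,Y_0;\Z/2)$.

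Decompose the exterior of $\Sigma$ into handles of index at most three, relative to $Y_0$. Let $Q$ be the union of a collar of $Y_0$ and the handles of index at most two. Let $Z$ be the closure of $Z_0\setminus Q$, and put $Y=\del Z$. Then $Z$ is a disc bundle over $\Sigma$ with $1$-handles attached, and $Y$ is connected.

Since $(B\pi,M)$ is $2$-connected, $b|_Q$ lifts rel.\ $Y_0$ to a map $q\colon Q\to M^\circ$. The obstruction to extending the identification $\tau\cong q^*T(M\times I)$ from $Y_0$ to $Q$ lies in $H^2(Q,Y_0;\Z/2)$. If $\wt M$ is spin, it vanishes by the choice of $\Sigma$. Otherwise we remove it by changing $q$ on $2$-handles by spheres with $w\ne0$, which does not affect the map to $B\pi$.

Hirsch's theorem \cite{Hirsch} now gives an immersion $Q\to M^\circ\times[0,1)$ that lifts $q$ up to homotopy and has normal bundle $\det TQ$. We may take it to send the collar to $Y_0\times[0,\frac12]$ and the rest into $M^\circ\times(\frac12,1)$. By general position, the cores of the handles are disjointly embedded. After shrinking $Q$ towards the collar and the cores, we have an embedding.

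In particular $Y$ is embedded in $M^\circ\times(0,1)$ with a nowhere zero normal field. We have $w_2(M\times I)|_Y=w_2(Y)+w_1(Y)^2=0$. As $Q$ maps into $M$, the pair $(Z,Y)$ represents $\zeta$.

\emph{Step 3: the submanifold $U$.} Let $D\subset Z$ be a normal disc of $\Sigma$. Its boundary is nullhomotopic in $B\pi$, hence in $M\times I$. Extend the embedding of $Y$ to a generic map on $Y\cup D$. This embeds $D$, whose interior meets $Y$ in finitely many points. Let $U$ be a regular neighborhood of the image, so $U\simeq(Y\cup D)\vee\bigvee S^1$. This gives (2).

Write $Z$ as a $1$-handlebody $Z^{1}$, pushed into the interior, together with one $2$-handle whose cocore is $D$. Then $Z\setminus\operatorname{int}Z^{1}$ deformation retracts to $Y\cup D$. So $\pi_1(Y\cup D)=\pi_1(Z)$, and $U\cup_{Y\cup D}Z\simeq\Sigma\vee\bigvee S^1$ is a model for $BG$. This gives (1). Since $\pi_2(B\pi)=0$, we may arrange that $b$ agrees with the chosen map on $D$. Then $[Z,Y]\in H_4(BG,U;\Z/2)$ maps to $\zeta$.

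Finally let $Y'=\del Z^{1}$. It has free fundamental group, and is homologous to $Y$ in $Y\cup D$. The $2$-handle is a cycle modulo two, so every $u\in H^1(Y';\Z/2)$ extends over $Z$. Hence $\langle w_2(U)u,[Y']\rangle=\langle w_2(U)u,[Y]\rangle=0$. By duality on $Y'$, this gives (3).
\end{proof}

\begin{lemma}\label{rigid}
Let $U$ be as in Lemma \ref{embed}. If $U'\to U$ is a homotopy equivalence that is a homeomorphism on the boundary, then $U'$ is homeomorphic to $U$ rel.\ boundary.
\end{lemma}
\begin{proof}
The group $G$ is a Farrell--Jones group and $BG$ is a $2$-complex. So $\Wh(G)=0$, and $H_1(G;\Z)\to L_5(\Z G)$ is an isomorphism. The map $U\to BG$ has a homotopy section, so $H_6(U;\LL)\to L_6(\Z G)$ is onto by \eqref{FJ}. This verifies (2) of Proposition \ref{cancel}.

Consider the classes $k$ and $l$ of the normal invariant of $U'\to U$. The class $k$ is zero or dual to $Y$. As $Y$ can be pushed off itself, $k^2=0$. The surgery obstruction vanishes and $H_1(G;\Z)$ has no odd torsion, so $l=0$ by (S2). Put $X=U\cup-U'$. By (S2), the images of $\ks(X)\cap[X]$ in $H_1(G;\Z/2)$ and of $L_1(X)\cap[X]$ in $H_1(G;\Q)$ agree with those for the double of $U$. So both are zero.

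Homotopy invariance of $w_2$ makes $X$ an element of $\Omega_5^{\Top}(U;w_2)$. The spectral sequence of $U$ gives an exact sequence
\[H_1(G;\Z)\to\Omega_5^{\Top}(U;w_2)\to H_3(U;\Z/2),\]
in which a loop $g$ maps to $g\times E_8$. Similarly $\Omega_5^{\Top}(Y';0)\cong H_1(Y';\Z)\oplus H_3(Y';\Z/2)$. Here the top class survives because the bordism of a point splits off, and the extension is split by the map to the graph $B\pi_1(Y')$.

Thus $[X]$ is the sum of a class $g\times E_8$ and the image of a torsion element of $\Omega_5^{\Top}(Y';0)$. The group $\pi_2(Y')\cong H^1_c(\wt{Y'};\Z)$ is free abelian. By Lemma \ref{bordism}(1), the torsion element dies in the $2$-type of $Y'$, and hence in the $2$-type $P$ of $U$.

We conclude that $[X]=[g\times E_8]$ in $\Omega_5^{\Top}(P;w_2)$. Comparing $\ks$ and $L_1$ shows that $g$ vanishes modulo two and rationally. Since $H_1(G;\Z)$ is $\Z^r$ or $\Z^r\oplus\Z/2$, we get $g=0$. Now Proposition \ref{cancel} applies.
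\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Given $\zeta$, choose $U$ as in Lemma \ref{embed}. By naturality of \eqref{les}, the image of $\zeta$ in $\cS_6(M)$ comes from $\cS_6(U)$. By (S1), the associated $s$-cobordism is obtained from $M\times I$ by replacing $U$ with the domain $U'$ of a structure on $U$. By Lemma \ref{rigid}, it is homeomorphic to $M\times I$ rel.\ boundary.
\end{proof}

We turn to the smooth category. By (S3), the map $\cH^{\Diff}(M_0,M_1,h)\to\cH^{\Top}(M_0,M_1,h)$ has image $\ks^{-1}(0)$. Its nonempty fibers are the orbits of the action $W\mapsto W_z$ of $H_2(M_1;\Z/2)$ that changes the smoothing.

\begin{prop}\label{smooth}
For every $\pi$, this action factors through $H_2(\pi;\Z/2)$. It is trivial if $\wt M_1$ is not spin.
\end{prop}
\begin{proof}
The kernel of the surjection $H_2(M_1;\Z/2)\to H_2(\pi;\Z/2)$ consists of spherical classes. If $z$ is spherical, let $U\subset W$ be a neighborhood of an embedded sphere representing it. If $\wt M_1$ is not spin and $z$ is arbitrary, represent $z$ by an embedded connected surface $\Sigma$. After adding crosscaps, $\Sigma$ is nonorientable and aspherical. In this case let $U$ be a neighborhood of $\Sigma\vee S^2$, where $w$ is nonzero on the sphere.

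In both cases $W_z$ is obtained by replacing $U$ with another smoothing $U_z$. The manifold $U\cup-U_z$ bounds $U\times I$ topologically. By Lemma \ref{bordism}(2) or (3), it bounds smoothly over the $2$-type of $U$.

The group $G=\pi_1(U)$ has $\Wh(G)=0$. It also has $L_6(\Z G)=L_6(\Z)=\Z/2$, because $H_2(G;\Z)=0$. The generator is realized smoothly, by connected sum with the Kervaire surgery problem $S^3\times S^3\to S^6$. Proposition \ref{cancel} gives a diffeomorphism $U_z\cong U$ rel.\ boundary, and hence $W_z\cong W$.
\end{proof}

\section{Proof of the main theorems}\label{proof}
\begin{proof}[Proof of Theorem \ref{all}]
Part (1) is Proposition \ref{exist}.

For (2), put $M=M_1$ and let $S$ be the image of $\cS_6(M)$ in $\cS_6(B\pi)$. By \eqref{les}, \eqref{kerphi} and Theorem \ref{local}, the kernel of $\varphi\colon\cH^{\Top}(M)\to\hAut(M)$ is a quotient of $S$. This gives the first bound.

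By (S1) and Lemma \ref{spinch}, $K(M)/\ker\varphi$ is a quotient of the kernel of
\[(A_0/2A)_\pi\to(A/2A)_\pi\xrightarrow{\ \iota\ }\cS_5(M).\]
The kernel of $\iota$ is $\cS_6(B\pi)/S$. The first map is the identity if $w=0$. If $w\ne0$, its kernel is a quotient of $H_1(\pi;\Z/2)$, by the homology sequence of $0\to A_0/2A\to A/2A\to\Z/2\to0$. This gives the stated bounds on $|K(M)|$.

In (3), injectivity is Proposition \ref{smooth}. By Proposition \ref{kappa}, stacking with an element of $K(M)$ turns any topological $s$-cobordism into one with $\ks=0$, without changing its class in $\cE$. This $s$-cobordism is smoothable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{FJ}, $\cS_5(B\pi)=\cS_6(B\pi)=0$. Theorem \ref{all} gives (1), which uses only $\cS_6(B\pi)=0$, and the surjectivity in (2). It also shows that $K(M_1)=1$ if $\wt M_1$ is spin.

Otherwise $|K(M_1)|\le|H_1(\pi;\Z/2)|<\infty$, so the surjection $\kappa$ is an isomorphism. This proves (2). It also shows that $\ks$, when defined, maps each fiber over $\cE$ bijectively to $H_1(\pi;\Z/2)$. Part (3) now follows from Proposition \ref{smooth}.
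\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Composition with $F$ identifies $\cE(M_0,M_1,h)$ with $\hAut(M_0)/\cP$. Combine Theorem \ref{main} and the last paragraph of its proof with Proposition \ref{computeE}. The maps $\Delta$, $\Theta$ and $\ks$ are homomorphisms on untwisted elements.
\end{proof}

We finish with two signature computations. Suppose that $\pi$ is a torsion-free Farrell--Jones group, $\del M$ is connected, and $\pi_1(\del M)\to\pi$ is onto. Put $U=M\times I$. For a self-equivalence $g$ of $U$ rel.\ boundary, glue two copies of $U\times I$ by $g$ on $U\times\{1\}$ and by the identity on the rest of the boundary. The result is a Poincar\'e complex $E_g$ with fundamental group $\pi$.

The complex $C_*(U;\Lambda)$ is equivalent to a projective complex in degrees $\le2$. By duality, $C_*(E_g;\Lambda)$ is equivalent to a projective complex that is zero in degree three. Algebraic surgery below the middle dimension shows that $E_g$ has zero symmetric signature in
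\[L^6(\Q\pi)\otimes\Q\cong L_6(\Z\pi)\otimes\Q\cong H_6(\pi;\Q)\oplus H_2(\pi;\Q).\]
For a closed manifold $E$, this signature is the image of $([E],L_1(E)\cap[E])$; see \cite{Ran}.

\begin{prop}\label{sharp}
The surjectivity in Theorem \ref{main}(2) fails for some manifolds with $\pi=\Z^5$. If $M$ is a $2$-handlebody with $\pi=\Z^6$, then $\varphi\colon\cH^{\Top}(M)\to\hAut(M)$ has infinite kernel.
\end{prop}
\begin{proof}
For $\pi=\Z^5$, choose $\theta\in L_5(\Z\pi)$ with nonzero image in $\cS_5(B\pi)\cong\Z$. Start with any smooth $4$-manifold with this group. After stabilizing it by copies of $S^2\times S^2$, there is a smooth normal bordism from the identity to a homotopy equivalence $f$, with surgery obstruction $\theta$ \cite[Theorem 3.1]{CS}. Then $\bar s(f)\ne0$, although both manifolds are smooth.

For $\pi=\Z^6$, let $\theta\in L_6(\Z\pi)$ have nonzero component in $H_6(\pi;\Q)$. Wall realization gives a normal bordism from $U$ to some $U'\in\ker\varphi$. Suppose that $U'\cong U$ rel.\ boundary. Gluing this bordism to $U\times I$ then gives a closed manifold $E$, with a degree one normal map to some $E_g$ whose surgery obstruction is $\theta$.

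Since $E_g$ has zero signature, $[E]$ has nonzero image in $H_6(\Z^6;\Q)$. This is also the image of $[E_g]$. But $H^3(E_g;\Q)=0$, so every product of six classes of degree one vanishes on $E_g$, a contradiction. The same applies to all nonzero multiples of $\theta$, so $U'$ has infinite order.
\end{proof}

\begin{prop}\label{free}
In Theorem \ref{main}(3), suppose that $\wt M_1$ is spin, $\del M_1$ is connected, and $\pi_1(\del M_1)\to\pi$ is onto. If $\cd\pi\le3$ and $H_2(\pi;\Z)$ has no $2$-torsion, then the action of $H_2(\pi;\Z/2)$ is free.
\end{prop}
\begin{proof}
Suppose $W_z\cong W$. Stacking with the inverse of $W$ gives a diffeomorphism $g\colon U_z\to U$ rel.\ boundary, where $U=M_1\times I$. Regard $g$ as a homeomorphism of $U$. Then $E_g$ is a topological manifold, and $\ks(E_g)$ is dual to $z$.

The group $H^2(E_g;\Z/2)$ injects into $H^2(U;\Z/2)$, so $w_2(E_g)$ comes from a class $w$ on $B\pi$. As $\cd\pi\le3$, the only term of total degree six in the spectral sequence for $\Omega_6^{\Top}(B\pi;w)$ is $H_2(\pi;\Omega_4^{\Top\mathrm{Spin}})$. Let $\xi\in H_2(\pi;\Z)$ represent $[E_g]$. Then $\ks(E_g)\cap[E_g]$ maps to $\xi\bmod2$, and $L_1(E_g)\cap[E_g]$ maps rationally to $8\xi$. The signature vanishes, so $\xi$ is torsion, and hence of odd order. Thus $z$ is zero in $H_2(\pi;\Z/2)$.
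\end{proof}

\section{Pseudoisotopies}\label{pseudo}
Two $\CAT$-automorphisms of $M$ fixing the boundary are pseudoisotopic exactly when their mapping cylinders are isomorphic rel.\ boundary. So the group $\tilde\pi_0\mathrm{Homeo}^+(M,\del M)$ of pseudoisotopy classes embeds in $\cH^{\Top}(M)$, and likewise in the smooth category.

\begin{cor}\label{pi}
Let $M$ be a $4$-manifold with fundamental group $\pi$.
\begin{enumerate}
\item If $\pi$ is a Farrell--Jones group with $\cd\pi\le5$, then homeomorphisms of $M$ that are homotopic rel.\ boundary are topologically pseudoisotopic.
\item If $M$ is smooth and $\wt M$ is not spin, then topologically pseudoisotopic diffeomorphisms of $M$ are smoothly pseudoisotopic. This holds for every $\pi$.
\item Let $\pi$ be a good Farrell--Jones group with $\cd\pi\le4$, for example $\Z^n$ with $n\le4$. If $\del M$ is connected and $\pi_1(\del M)\to\pi$ is onto, then
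\[\tilde\pi_0\mathrm{Homeo}^+(M,\del M)\cong\begin{cases}\cV(M)&\text{if $\wt M$ is spin,}\\H_1(\pi;\Z/2)\times\cV(M)&\text{otherwise.}\end{cases}\]
\end{enumerate}
\end{cor}
\begin{proof}
Part (1) follows from Theorem \ref{all}(2) and \eqref{FJ}, and part (2) from Theorem \ref{all}(3). For good $\pi$, every topological $s$-cobordism is a product \cite[Theorem 7.1A]{FQ}. So the embedding above is onto, and (3) follows from Theorem \ref{explicit}.
\end{proof}

Part (1) was known for trivial $\pi$ \cite{OP}, and \cite{KK} proves the smooth analogue for closed manifolds with free $\pi$. Orson--Powell--Randal-Williams \cite{OPR} obtain the conclusion of (2) when $H_1(\pi;\Z)$ has no $2$-torsion and the assembly map $H_2(\pi;\Z_{(2)})\to L_6(\Z\pi)_{(2)}$ is trivial. They also give counterexamples with spin universal cover, so the hypothesis in (2) cannot be dropped. Part (3) extends the pseudoisotopy classification of \cite{OP} to nontrivial fundamental groups.

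\end{document}
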